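\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}

\title{A Polynomial Quantum Speedup over First-Order Methods\\ for Black-Box Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that quantum algorithms can minimize general convex functions with polynomially fewer queries than every classical first-order method. For a convex $G$-Lipschitz function on a ball of radius $R$ in $\R^d$, and $\kappa=GR/\epsilon$, we find an $\epsilon$-approximate minimizer with
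$\cO\big((d^{1/3}\kappa+\sqrt{d\kappa})\log(2d\kappa)\big)$
quantum queries to function values. Randomized algorithms need $\Omega(\min\{d,\kappa^2\})$ queries even with subgradients, and the best previous quantum bound was $\tO(\min\{d,\kappa^2\})$. The speedup is polynomial for $d$ between $\kappa^{3/2}$ and $\kappa^3$. At $d=\kappa^2$ the cost falls from $d$ to $\tO(d^{5/6})$. On the cube, $\ell_\infty$-Lipschitz convex functions can be minimized to constant accuracy with $\tO(d^{2/3})$ queries, against $\Theta(d)$ classically. We also go below the optimal deterministic rate for uniformly convex functions whose gradient is H\"older continuous of degree $\nu<1/5$. The algorithm simulates a quantum particle in a shrinking sublevel set whose wall gives way under hard collisions.
\end{abstract}

\section{Introduction}

The oracle complexity of convex minimization is well understood for classical algorithms. For Lipschitz functions, with $\kappa=GR/\epsilon$, the subgradient method uses $\cO(\kappa^2)$ queries and cutting-plane methods use $\cO(d\log 2\kappa)$. The better of the two is optimal up to logarithmic factors \citep{NY}. For H\"older smooth and uniformly convex functions, \citet{BB} prove tight deterministic lower bounds and ask for their extension to randomized algorithms. Behind this lies a broader question: do the classical rates hold for every algorithm that accesses the function as a black box?

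For quantum algorithms the evidence has pointed to yes. \citet{GKNSa} prove that $\Omega(\kappa^2)$ quantum queries are needed once $d$ is about $\kappa^4$. At the other end, \citet{Childs} and \citet{Aug26} prove that about $d$ queries are needed at high accuracy. So the subgradient method and cutting-plane methods are each optimal in a regime of their own. The range between these regimes has remained open. It contains $d=\kappa^2$, the dimension of the classical hard instances.

We show that the answer in this range is no. Theorem~\ref{thm:main} minimizes every Lipschitz convex function with
\[
\cO\Big(\big(d^{1/3}\kappa+\sqrt{d\kappa}\big)\log(2d\kappa)\Big)
\]
quantum value queries. This is polynomially below the randomized first-order lower bound whenever $\kappa^{3/2+c}\le d\le\kappa^{3-c}$ for a fixed $c>0$. To our knowledge it is the first polynomial quantum speedup over first-order methods for general convex functions. It also shows that the dimension in the lower bound of \citet{GKNSa} cannot be reduced to $\kappa^{3-c}$.

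Theorem~\ref{thm:width} sharpens the bound when the subgradients lie in a set of small Gaussian width. It gives $\tO(d^{2/3}/\epsilon)$ queries on the cube. For maxima of polynomially many affine functions, it improves on the subgradient method for all $\kappa^2\le d\le\kappa^{4-c}$. Theorem~\ref{thm:holder} treats the first-order case of the asymmetric setting of \citet{BB}. All our bounds count queries only, and we make no claim about gate complexity.

\section{Related Work}

\paragraph{Upper Bounds.} Quantum gradient estimation replaces a subgradient query by a few value queries. This leads to algorithms with $\tO(d)$ queries \citep{CCLW,AGGW} and with $\tO(\kappa^2)$ queries \citep{Aug25}, which match the classical first-order counts. \citet{GKNSa} use the group testing algorithm of \citet{Belovs} to obtain a quadratic speedup on the particular family $\max_i z_ix_i$ with $z_i=\pm1$, where the coordinate system is known. \citet{Leng} proposed minimizing functions by Schr\"odinger dynamics. \citet{QHD} bound the cost of that method by $\tO(d^{3/2}\kappa^2)$ queries, and give conditional evidence that it yields no speedup with exact values. Like those analyses, and their classical predecessor \citep{SBC}, ours uses a Lyapunov function with a position--momentum cross term.

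Our simulation step builds on state conversion by the adversary method \citep{LMRSS}, in the catalyst form of \citet{BY} and \citet{BJY}. \citet{Chena,Chenb} and \citet{WY} combine that framework with Cayley transforms to simulate Hamiltonians and Lindbladians at a cost governed by operator norms. Lemma~\ref{lem:sim} is a state-dependent version of this idea, and we prove it in full. The main new ingredients here are the dynamics and their energy analysis.

\paragraph{Lower Bounds.} We compare with the following result of \citet{GKNSa}. In dimension $\lfloor0.9\kappa^2\rfloor$, every bounded-error randomized algorithm with values and subgradients needs $\Omega(\kappa^2)$ queries. Padding the dimension or relaxing the accuracy gives $\Omega(\min\{d,\kappa^2\})$ in general. For $\ell_\infty$-Lipschitz functions on the cube, the randomized complexity is $\Theta(d\log(1/\epsilon))$ \citep{NY,BGP}. Under H\"older smoothness and uniform convexity, deterministic lower bounds are due to \citet{Doikov} at first order and \citet{BB} at all orders. For quantum algorithms, \citet{GKNSb} rule out polynomial speedups at every order of smoothness in sufficiently high dimension. \citet{Aug26} rule them out for strongly convex quadratics at constant accuracy in every dimension.

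\section{Preliminaries and Settings}

\paragraph{Notations.} Points of $\R^d$ are bold, and $\nrm{\cdot}$ is the Euclidean, Hilbert space or operator norm. We write $a_+=\max\{a,0\}$, and $\xi$ is a standard Gaussian vector in $\R^d$. The momentum operator on $L^2(\R^d)$ is $\p=-i\nabla$. A function of $\x$ also denotes the operator of multiplication by it. The notation $\tO$ hides polylogarithmic factors in $d$ and $\kappa$.

\subsection{Definitions}

\begin{definition}[Quantum Value Queries]
The algorithm chooses a finite set of points and a precision $\eta>0$. A query is the unitary $|\x,b\rangle\mapsto|\x,b\oplus\hat f(\x)\rangle$, where $\hat f(\x)$ is a fixed-length binary number within $\eta$ of $f(\x)$. Unitaries and measurements that do not depend on $f$ are free. The algorithm minimizes $f$ to accuracy $\epsilon$ if, with probability at least $2/3$, it returns $\x$ with $f(\x)\le\min f+\epsilon$.
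\end{definition}

Precision $\eta=\epsilon/\mathrm{poly}(d,\kappa)$ will suffice throughout.

\begin{definition}[Lipschitz Continuity with Gaussian Width]
For $1\le w\le\sqrt d$, a function $f$ is $(G,w)$-Lipschitz if $|f(\x)-f(\y)|\le G\nrm{\x-\y}_\circ$ for some seminorm $\nrm{\cdot}_\circ\le\nrm{\cdot}$ with $\E\nrm{\xi}_\circ\le w$.
\end{definition}

The algorithm knows $G$ and $w$ but need not know the seminorm. Every $G$-Lipschitz function is $(G,\sqrt d)$-Lipschitz.

\begin{definition}[H\"older Smoothness and Uniform Convexity]
A differentiable function $F$ is $(H,\nu)$-H\"older smooth on $\mathcal Q$ if $\nrm{\nabla F(\x)-\nabla F(\y)}\le H\nrm{\x-\y}^\nu$ for all $\x,\y\in\mathcal Q$. It is $(\sigma,q)$-uniformly convex on $\mathcal Q$ if $F(\y)\ge F(\x)+\nabla F(\x)\cdot(\y-\x)+\frac\sigma q\nrm{\y-\x}^q$ for all $\x,\y\in\mathcal Q$.
\end{definition}

\section{Upper Bound for the Lipschitz Case}\label{sec:main}

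We first describe a class of dynamics and bound the cost of simulating them. We then construct a member of the class that minimizes a convex function.

\subsection{Jump Dynamics and Their Simulation}

The following is the standard quantum-jump description of an open system \citep{Davies}. The jump times are kept as part of the state.

\begin{definition}[Jump System]\label{def:jump}
Fix a mass $m>0$ and an integer $n\ge1$, and let $K=\p\cdot\p/(2m)$. A jump system consists of a Schwartz function $\psi_0$ of unit $L^2$ norm and real functions $U_j(t,\x)$, $L_j(t,\x)$ on $[0,1]\times\R^d$ for $0\le j\le n$. These functions are smooth, bounded together with all their derivatives, and satisfy $L_n=0$. Put
\[
\Gamma_j=L_j^2,\qquad z_j=\tfrac12\Gamma_j+iU_j,
\]
and let $Y_j(t,s)$ be the propagator of $\partial_t\psi=-(iK+z_j)\psi$. A record is a tuple $r=(t_1<\dots<t_j)$ in $[0,1]$ with $0\le j\le n$. The state at time $t$ is
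\[
\Psi(t)(r)=Y_j(t,t_j)L_{j-1}(t_j)\,Y_{j-1}(t_j,t_{j-1})\cdots L_0(t_1)\,Y_0(t_1,0)\,\psi_0
\]
if all times in $r$ are at most $t$, and $\Psi(t)(r)=0$ otherwise. It lies in $\mathcal H=L^2(\Omega\times\R^d)$. Here $\Omega$ is the set of records, with Lebesgue measure for each $j\ge1$ and mass one on the empty record.
\end{definition}

Thus, after $j$ jumps, the particle moves in the potential $U_j$ and jumps again at rate $\Gamma_j$. A family of operators $B=(B_j)$ acts on $\mathcal H$ by applying $B_j$ on records of length $j$. We write $\av{B}_t=\av{\Psi(t),B\Psi(t)}$. The next two lemmas are proved in Appendix~\ref{app:jump}.

\begin{lemma}\label{lem:evol}
Let $\Psi,\Psi'$ be the states of two jump systems with the same $d,m,n$. Let each $B_j(t)$ be the sum of a fixed polynomial in $(\x,\p)$ and a smooth function of $(t,\x)$ that is bounded together with all its derivatives. With $B_{n+1}=0$,
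\[
\frac{d}{dt}\av{\Psi,B\Psi'}
=\big\langle\Psi,\big(\partial_tB_j+i[K,B_j]-\bar z_jB_j-B_jz'_j+L_jB_{j+1}L'_j\big)\Psi'\big\rangle .
\]
In particular, $\nrm{\Psi(t)}=1$ for all $t$.
\end{lemma}

For $W>0$ and the standard basis $e_0,e_1,e_2$ of $\C^3$, define
\begin{equation}\label{eq:O}
\omega=\frac{(W-z_j)e_1+\sqrt{2W}L_je_2}{W+z_j},\qquad
O=I-(e_0-\omega)(e_0-\omega)^\dagger .
\end{equation}
Since $|W+z_j|^2-|W-z_j|^2=2W\Gamma_j$, the vector $\omega$ has unit length. So $O$ is a reflection with $Oe_0=\omega$. We let it act pointwise in $(t,r,\x)$ on $\mathcal L=L^2([0,1];\mathcal H)\otimes\C^3$. Applying $O$ requires only the values of $U_j$ and $L_j$ at the point $(t,\x)$.

\begin{lemma}\label{lem:sim}
Consider any family of jump systems with the same $d,m,n$, each satisfying
\begin{equation}\label{eq:moment}
\int_0^1\av{U^2+\Gamma^2/4}_t\,dt\le2W^2 .
\end{equation}
For every $N\ge1$ there is a circuit with the following properties. It consists of $N$ controlled applications of $O$ and of unitaries that are the same for the whole family. For each system, it maps $\Psi(0)$ to within distance $2\sqrt{3W/N}$ of $\Psi(1)$, both tensored with a fixed ancilla state.
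\end{lemma}

The cost therefore depends on the size of the potential where the particle is, and not on its supremum.

We explain informally how to use this. Let $g$ be a $\lambda$-Lipschitz convex function. We confine the particle to a sublevel set of $g$ by a steep wall, and lower the level by a constant in unit time. Convexity keeps the total energy of order $m$. The particle meets the potential only in a thin layer, of width $\ell$ in the values of $g$. So the typical height $W$ that it sees can be far below $m$.

The obstacle is that a fast particle can climb high up the wall and violate \eqref{eq:moment}. Jumps act as a relief valve. When the particle climbs above height $W$, the wall retreats by $\ell$, which removes a constant fraction of the potential energy. Each jump removes energy of order at least $W$, so there are about $m/W$ jumps at most. Their total retreat is small if $\ell\lesssim W/m$. A jump also localizes the particle, which adds kinetic energy of about $\lambda^2/(m\ell^2)$, and this must stay below $W$. The two requirements can be met once $W^3\gtrsim\lambda^2m$. A wave packet of radius $1/\lambda$ has momentum about $d\lambda$, which leads to $m\approx d\lambda$ and $W\approx d^{1/3}\lambda$.

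\subsection{The Upper Bound: Wall Construction and Energy Analysis}

\begin{theorem}\label{thm:main}
Let $f$ be convex and $G$-Lipschitz, either on the Euclidean ball of radius $R$ in $\R^d$, or on $\R^d$ with a minimizer of norm at most $R$. Let $\kappa=GR/\epsilon\ge1$. There is a quantum algorithm that minimizes every such $f$ to accuracy $\epsilon$ with
\[
\cO\Big(\big(d^{1/3}\kappa+\sqrt{d\kappa}\big)\log(2d\kappa)\Big)
\]
value queries.
\end{theorem}

\begin{proof}
Let $\lambda\ge1$ and $P\ge\max\{d,\lambda\}$. Call a convex $\lambda$-Lipschitz function $g:\R^d\to\R$ \emph{admissible} if
\begin{equation}\label{eq:adm}
g(\mathbf 0)=0,\qquad \min g\le-1,\qquad g(\x)\ge1\ \text{ for }\nrm{\x}>1,\qquad
\E\big[g(\sqrt d\,\xi/P)_+\big]\le10^{-6}.
\end{equation}
Steps 1--6 prove the following lemma, and Step 7 applies it repeatedly.

\begin{lemma}\label{lem:descent}
There is a quantum algorithm, depending only on $d,\lambda,P$, that makes
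$\cO\big(((\lambda^2P)^{1/3}+\sqrt P)\log3P\big)$
value queries to $\min\{g,1\}$. For every admissible $g$, with probability at least $1/2$, it returns a point $\x$ with $g(\x)\le-1/20$.
\end{lemma}

\subsubsection{Construction of the Moving Wall}

\emph{1. Parameters.} Let $A=20000$ and
\[
m=A^2P\ln3P,\quad k=\ln m,\quad
n=\Big\lfloor\min\Big\{\sqrt m,\Big(\frac{m}{k\lambda}\Big)^{2/3}\Big\}\Big\rfloor,\quad
W=\frac{Am}{n},\quad \ell=\frac1{20n}.
\]
Also let $N=\lceil1200W\rceil$ and $\delta=\ell/(4500k\lambda N)$. We have $1\le k\le(2\ln A+2)\ln3P\le\sqrt A\ln3P$. Hence $m/(k\lambda)\ge A^{3/2}$, and therefore
\begin{equation}\label{eq:par}
A\le n\le\sqrt m,\qquad An\le A\sqrt m\le W\le m,\qquad k^2\lambda^2n^3\le m^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:W}
W\le2A\max\{\sqrt m,(k^2\lambda^2m)^{1/3}\}=\cO\big(((\lambda^2P)^{1/3}+\sqrt P)\log3P\big).
\end{equation}

\emph{2. Smoothing and Clipping.} Fix an admissible $g$ and a minimizer $\x^\ast$, so that $\nrm{\x^\ast}\le1$. Write $\X=\x-\x^\ast$. Convolve $g$ with a smooth even probability density supported in the ball of radius $\delta$, and subtract $\lambda\delta$. The result $g_\delta$ is smooth, convex and $\lambda$-Lipschitz. Its derivatives of every positive order are bounded, and $g-\lambda\delta\le g_\delta\le g$.

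Fix a smooth $\chi:\R\to\R$ with $\chi(0)=0$ and $0\le\chi'\le1$, such that $\chi'=1$ on $[-\frac12,\frac12]$ and $\chi'=0$ outside $(-1,1)$. Let $\varphi=\chi\circ g_\delta$. This function is bounded and $\lambda$-Lipschitz. Convexity gives $\X\cdot\nabla g_\delta\ge g_\delta(\x)-g_\delta(\x^\ast)\ge g_\delta(\x)+1$. Consequently,
\begin{equation}\label{eq:star}
\X\cdot\nabla\varphi\ge0\ \text{ everywhere},\qquad
\X\cdot\nabla\varphi\ge\tfrac12\ \text{ where }|g_\delta|\le\tfrac12 .
\end{equation}

\emph{3. The Wall and the Initial State.} For $0\le j<n$ define
\begin{equation}\label{eq:wall}
s_j(t)=\frac1{20}-\frac t4+j\ell,\qquad
y_j=\frac{\varphi(\x)-s_j(t)}{\ell},\qquad
U_j=We^{y_j},\qquad
\Gamma_j=\frac{U_j}{1+e^{-ky_j}},
\end{equation}
and let $L_j=\sqrt{\Gamma_j}$. The wall sits at level $s_j(t)$. It descends at speed $1/4$ and retreats by $\ell$ at each jump. We set $U_n=L_n=0$, so the $n$-th jump removes the wall. Since $\varphi$ is bounded, these functions meet the requirements of Definition~\ref{def:jump}.

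Let $\gamma$ be the square root of the density of $\sqrt d\,\xi/P$. The algorithm starts from $\gamma$, which does not depend on $g$. The analysis uses the nearby state given by the next lemma, proved in Appendix~\ref{app:wall}.

\begin{lemma}\label{lem:init}
There is a real Schwartz function $\psi_0$ of unit norm, supported in $\{\varphi\le1/20\}$, with $\nrm{\psi_0-\gamma}\le0.02$, $\nrm{\nabla\psi_0}\le m$ and $\nrm{\X\psi_0}^2\le3$.
\end{lemma}

This assigns a jump system to every admissible $g$.

\subsubsection{Energy Analysis}

\emph{4. Pointwise Inequalities.} The next lemma controls the work done by the wall, the jump rate, and the heating caused by jumps.

\begin{lemma}\label{lem:point}
For all $t,\x,j$, with the index $j$ suppressed,
\begin{itemize}
\item[(i)] $\partial_tU\le\frac12\X\cdot\nabla U+\frac1{10}\Gamma U+W$;
\item[(ii)] $W\Gamma\le3\Gamma U+W$;
\item[(iii)] $\nrm{\nabla L}^2/(2m)\le\frac1{10}\Gamma U+W$.
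\end{itemize}
\end{lemma}

\begin{proof}
The case $j=n$ is trivial. For $j<n$ we have $-\frac15\le s_j(t)\le\frac1{10}$.

(i) Here $\partial_tU=U/(4\ell)=5nU$ and $\X\cdot\nabla U=(U/\ell)\,\X\cdot\nabla\varphi\ge0$. So it suffices to bound $\partial_tU$ by one of the three terms on the right. If $|g_\delta|\le\frac12$, then \eqref{eq:star} gives $\frac12\X\cdot\nabla U\ge U/(4\ell)$. If $g_\delta>\frac12$, then $y\ge0$ and $\Gamma\ge W/2\ge50n$, so $\Gamma U/10\ge5nU$. If $g_\delta<-\frac12$, then $y\le-6n$, so $5nU\le5ne^{-6n}W\le W$.

(ii) If $y\ge-1$, then $W\le3U$. If $y<-1$, then $\Gamma\le We^{-k}=W/m\le1$.

(iii) The derivative of $\ln L$ with respect to $y$ lies between $0$ and $(1+k)/2\le k$. By \eqref{eq:par},
\[
\frac{\nrm{\nabla L}^2}{2m}\le\frac{k^2\lambda^2}{2m\ell^2}\,\Gamma
=\frac{200k^2\lambda^2n^2}{m}\,\Gamma\le\frac{200m}{n}\,\Gamma=\frac{W\Gamma}{100}.
\]
Now apply (ii).
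\end{proof}

\emph{5. The Lyapunov Function.}

\begin{lemma}\label{lem:energy}
We have $\av{U}_1\le200m$ and $\int_0^1\av{\Gamma U}_t\,dt\le500m$.
\end{lemma}

\begin{proof}
Let $Q=\X\cdot\X$ and $D=\frac12(\X\cdot\p+\p\cdot\X)$. When $\Psi'=\Psi$, the operator in Lemma~\ref{lem:evol} equals
\[
\partial_tB_j+i[K+U_j,B_j]-\tfrac12[L_j,[L_j,B_j]]+L_j(B_{j+1}-B_j)L_j .
\]
The commutators we need are
\[
i[K,Q]=\frac{2D}{m},\qquad i[K,D]=2K,\qquad i[U,D]=-\X\cdot\nabla U,\qquad
[L,[L,K]]=-\frac{\nrm{\nabla L}^2}{m},
\]
together with $[L,[L,D]]=0$. They give
\begin{align*}
\frac d{dt}\av{K+U}&=\Big\langle\partial_tU_j+\frac{\nrm{\nabla L_j}^2}{2m}-\Gamma_j(U_j-U_{j+1})\Big\rangle,\\
\frac d{dt}\av{D}&=2\av{K}-\av{\X\cdot\nabla U},\qquad\qquad
\frac d{dt}\av{Q}=\frac2m\av{D}.
\end{align*}
Define
\[
\mu=\av K+\frac m2\av Q,\qquad \Lambda=\mu+\av U+\frac12\av D .
\]
By Cauchy--Schwarz, $|\av D|\le\sqrt{2m\av K\av Q}\le\mu$. Hence $\Lambda\ge\av U+\mu/2\ge0$.

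For $j<n$ we have $U_j-U_{j+1}\ge(1-e^{-1})U_j\ge0.6\,U_j$. We add the three derivatives with the weights in $\Lambda$ and use Lemma~\ref{lem:point} (i) and (iii). The terms $\av{\X\cdot\nabla U}$ cancel, leaving
\[
\frac{d\Lambda}{dt}\le\av K+\av D+2W-0.4\av{\Gamma U}\le4\Lambda+2m-0.4\av{\Gamma U}.
\]
At time zero, Lemma~\ref{lem:init} gives $\av K\le m/2$, $\av Q\le3$ and $\av U\le W\le m$. Also $\av D=0$, because $\psi_0$ is real. Thus $\Lambda(0)\le3m$. Multiplying by $e^{-4t}$ and integrating yields
\[
\Lambda(1)+0.4\int_0^1\av{\Gamma U}_t\,dt\le e^4\Big(3m+\frac m2\Big)\le200m .\qedhere
\]
\end{proof}

\subsubsection{Upper Bound Derivation}

\emph{6. Success Probability and Cost.} Suppose we measure the number of jumps $J$ and the position $\x$ in the state $\Psi(1)$. Lemma~\ref{lem:evol} with $B_j=j$ gives $\E J=\int_0^1\av\Gamma_t\,dt$. By Lemma~\ref{lem:point} (ii) and Lemma~\ref{lem:energy},
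\[
\E J\le\frac{1500m}{W}+1\le\frac{1501n}{A},\qquad\text{so}\qquad\Pr[J=n]\le\frac{1501}A .
\]
For $j<n$ we have $s_j(1)\le-3/20$. So on the event that $J<n$ and $\varphi(\x)>-1/10$, we have $U\ge We^n$. By Markov's inequality this event has probability at most $200m/(We^n)\le200/A$. Since $\varphi\le-1/10$ implies $g_\delta\le-1/10$,
\begin{equation}\label{eq:success}
\Pr[g_\delta(\x)\le-1/10]\ge1-1701/A\ge0.9 .
\end{equation}

Next we check \eqref{eq:moment}. We have $U\le W$ where $y\le0$, and $U\le2\Gamma$ where $y\ge0$. Hence $U^2\le W^2+2\Gamma U$. Since $\Gamma\le U$ and $W^2\ge A^2m$,
\[
\int_0^1\av{U^2+\Gamma^2/4}_t\,dt\le\tfrac54(W^2+1000m)\le2W^2 .
\]
So Lemma~\ref{lem:sim} applies to the family of systems of all admissible $g$, with error $2\sqrt{3W/N}\le0.1$. At the point $\x$, the reflection $O$ depends on $g$ only through the number $\varphi(\x)$. This leads to the following lemma, proved in Appendix~\ref{app:wall}.

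\begin{lemma}\label{lem:precision}
Fix a finite $\delta$-net of the unit ball. Two value queries to $\min\{g,1\}$ on this net, at precision $\lambda\delta$, implement a controlled unitary $\hat O$ with $\nrm{\hat O-O}\le1/(100N)$.
\end{lemma}

The algorithm runs the circuit of Lemma~\ref{lem:sim} with $\gamma$ in place of $\psi_0$ and $\hat O$ in place of $O$. It then measures the net point nearest to $\x$ and returns it. The state before this measurement is within $0.1+0.02+0.01=0.13$ of the ideal one. A point with $g_\delta\le-1/10$ has $g<0$ and so lies in the unit ball. Its nearest net point has $g\le-1/10+2\lambda\delta\le-1/20$. By \eqref{eq:success}, the algorithm succeeds with probability at least $(\sqrt{0.9}-0.13)^2>1/2$. It makes $2N=\cO(W)$ queries. With \eqref{eq:W}, this proves Lemma~\ref{lem:descent}.

\emph{7. Restarting.} The next lemma, also proved in Appendix~\ref{app:wall}, reduces the problem on a ball to the problem on $\R^d$ after rescaling.

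\begin{lemma}\label{lem:extend}
Let $f$ be convex and $1$-Lipschitz with respect to a norm $\nrm\cdot_\circ$ on the unit ball of that norm. Put $\tau(\x)=\max\{1,\nrm\x_\circ\}$ and
\[
\tilde f(\x)=\tau(\x)\big(f(\x/\tau(\x))-f(\mathbf 0)+2\big).
\]
Then $\tilde f$ is convex on $\R^d$, is $5$-Lipschitz with respect to $\nrm\cdot_\circ$, and has a minimizer in the ball. Moreover, $f(\x/\tau(\x))-\min f\le\tilde f(\x)-\min\tilde f$ for all $\x$.
\end{lemma}

So let $f$ be convex and $(G,w)$-Lipschitz on $\R^d$, with a minimizer of norm at most $R$. We keep $w$ general for later use. For $1\le i\le I=\lceil\log_2 2\kappa\rceil$ let
\[
\Delta_i=2^{-i}GR,\qquad h_i(\x)=f(\x)-\min f+\Delta_i\nrm\x/R .
\]
The algorithm uses only differences of values of $h_i$, so it need not know $\min f$.

Phase $i$ starts at a point with $h_i\le4\Delta_i$ and aims to end at one with $h_i\le2\Delta_i$. The origin is a valid start for phase 1. Since $h_{i+1}\le h_i$, a successful phase provides a valid start for the next one. Success in phase $I$ gives accuracy $2\Delta_I\le\epsilon$.

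At the current point $\x$ of phase $i$, apply Lemma~\ref{lem:descent} to
\[
g(\y)=\frac{h_i(\x+9R\y)-h_i(\x)}{\Delta_i},\qquad
\lambda_i=18\cdot2^i,\qquad P_i=10^7\big(d+2^iw\sqrt d\big).
\]
Suppose $2\Delta_i<h_i(\x)\le4\Delta_i$. Then $g$ is admissible, for the following reasons.
\begin{itemize}
\item It is convex, vanishes at $\mathbf 0$, and has Lipschitz constant at most $9(2^i+1)\le\lambda_i$.
\item At the given minimizer of $f$ we have $h_i\le\Delta_i$, so $\min g\le-1$.
\item We have $\nrm\x\le4R$. So $\nrm\y>1$ implies $\nrm{\x+9R\y}\ge5R$, hence $h_i(\x+9R\y)\ge5\Delta_i$ and $g(\y)\ge1$.
\item $\E[g(\sqrt d\,\xi/P_i)_+]\le9(2^iw+\sqrt d)\sqrt d/P_i\le10^{-6}$.
\end{itemize}
Evaluate $g$ at the returned point $\y$ to within $1/100$. Move to $\x+9R\y$ if the estimate is at most $-1/30$, and otherwise stay. With this rule $h_i$ never increases, whether or not $g$ is admissible. While $h_i>2\Delta_i$, each trial decreases $h_i$ by at least $\Delta_i/20$ with conditional probability at least $1/2$. Forty such decreases complete the phase.

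In phase $i$ we run $40$ blocks of $I-i+8$ trials each. A union bound over the blocks shows that some phase fails with probability at most $\sum_i40\cdot2^{-(I-i+8)}<1/3$. The number of queries is
\begin{equation}\label{eq:total}
\cO\Big(\sum_{i=1}^I(I-i+8)\big((4^iP_i)^{1/3}+\sqrt{P_i}\big)\log3P_i\Big).
\end{equation}
For $w=\sqrt d$ we have $P_i=\Theta(2^id)$. Both $(4^iP_i)^{1/3}$ and $\sqrt{P_i}$ then grow geometrically in $i$, so the sum is within a constant factor of its last term. Since $2^I\le4\kappa$, Theorem~\ref{thm:main} follows.
\end{proof}

\section{Upper Bounds for Other Function Classes}\label{sec:other}

\subsection{Other Norms and Polyhedral Functions}

\begin{theorem}\label{thm:width}
Let $f$ be convex and $(G,w)$-Lipschitz on $\R^d$, with a minimizer of norm at most $R$. Let $\kappa=GR/\epsilon\ge1$ and $P=d+\kappa w\sqrt d$. Then $\tO\big((\kappa^2P)^{1/3}+\sqrt P\big)$ quantum value queries suffice to minimize $f$ to accuracy $\epsilon$.
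\end{theorem}

\begin{proof}
In \eqref{eq:total} we have $2^i\le4\kappa$, $P_i=\cO(P)$ and $I=\cO(\log2\kappa)$.
\end{proof}

\begin{corollary}\label{cor:classes}
The following numbers of quantum value queries suffice for accuracy $\epsilon$, where $\epsilon\le1$ in (i) and (ii).
\begin{itemize}
\item[(i)] $\tO(d^{2/3}/\epsilon)$, for convex functions on $[-1,1]^d$ that are $1$-Lipschitz in $\ell_\infty$.
\item[(ii)] $\tO(d^{5/6}/\epsilon)$, for convex functions on the unit ball of any known norm on $\R^d$ that are $1$-Lipschitz in that norm.
\item[(iii)] $\tO\big((d\kappa^2)^{1/3}+\sqrt d\big)$ when $d\ge\kappa^2$, for maxima of $\mathrm{poly}(d)$ unknown affine functions with slopes of norm at most $G$ and a minimizer of norm at most $R$.
\end{itemize}
\end{corollary}

\begin{proof}
We use the standard bound $\E\max_{l\le M}|\mathbf a_l\cdot\xi|\le\sqrt{2\ln2M}$ for vectors $\mathbf a_l$ of norm at most one.

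(i) Apply Lemma~\ref{lem:extend} and Theorem~\ref{thm:width} with $G=5$, $R=\sqrt d$ and $w\le\sqrt{2\ln2d}$. Then $\kappa=5\sqrt d/\epsilon$ and $P=\tO(d/\epsilon)$.

(ii) By John's theorem, a linear change of variables gives $\nrm\x/\sqrt d\le\nrm\x_\circ\le\nrm\x$. Apply Lemma~\ref{lem:extend} and Theorem~\ref{thm:main} with $\kappa=5\sqrt d/\epsilon$.

(iii) If the slopes are $G\mathbf a_1,\dots,G\mathbf a_M$, take $\nrm\x_\circ=\max_l|\mathbf a_l\cdot\x|$. Then $P=\tO(d)$.
\end{proof}

Part (i) gives a polynomial speedup at constant accuracy as $d$ grows, since the randomized first-order complexity on the cube is $\Theta(d\log(1/\epsilon))$.

\subsection{H\"older Smooth and Uniformly Convex Functions}

For first-order smoothness of degree $\nu$ and uniform convexity of degree $q>1+\nu$, the optimal dimension-free deterministic rate is
\[
T=\Big(\frac H\sigma\Big)^{\frac2{1+3\nu}}\Big(\frac\sigma\epsilon\Big)^{\frac{2(q-1-\nu)}{q(1+3\nu)}},
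\]
and the lower bound already holds in dimension of order $T$ \citep{Doikov,BB}. The two conditions can hold together only on a bounded set, so we impose them on a sublevel set.

\begin{theorem}\label{thm:holder}
Fix $\nu\in(0,1)$ and $q\ge2$. Let $F:\R^d\to\R$ be convex and differentiable, with $F(\mathbf 0)-\min F\le\Delta_0$ for a known $\Delta_0$. Suppose $F$ is $(H,\nu)$-H\"older smooth and $(\sigma,q)$-uniformly convex on $\mathcal Q=\{F\le\min F+2\Delta_0\}$. For $\epsilon\le\Delta_0$, it can be minimized to accuracy $\epsilon$ with $\tO(d^{1/3}\kappa+\sqrt{d\kappa})$ quantum value queries, where
\[
\kappa=\Big(\frac H\epsilon\Big)^{\frac1{1+\nu}}\Big(\frac\epsilon\sigma\Big)^{\frac1q}=T^{\frac{1+3\nu}{2+2\nu}} .
\]
For $d=\Theta(T)$ this is $\tO\big(T^{\frac13+\frac{1+3\nu}{2+2\nu}}\big)$, and the exponent is below one when $\nu<1/5$.
\end{theorem}

\begin{proof}
We need the following standard gradient bound, proved in Appendix~\ref{app:other}.

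\begin{lemma}\label{lem:grad}
For $\x\in\mathcal Q$, we have $\nrm{\nabla F(\x)}\le2H^{\frac1{1+\nu}}(F(\x)-\min F)^{\frac\nu{1+\nu}}$.
\end{lemma}

Run the phases of Step 7 with $h_i=F-\min F$ and $\Delta_i=2^{-i-1}\Delta_0$, up to the first $I\ge1$ with $2\Delta_I\le\epsilon$. The set $\{h_i\le5\Delta_i\}$ is contained in $\mathcal Q$. By uniform convexity it lies within distance $\rho_i=(5q\Delta_i/\sigma)^{1/q}$ of the minimizer. At a current point $\x$ with $h_i(\x)\le4\Delta_i$, use
\[
g(\y)=\big(F(\x+2\rho_i\y)-F(\x)\big)/\Delta_i .
\]
The set $Z=\{g\le1\}$ lies in the unit ball. By Lemma~\ref{lem:grad}, on $Z$ we have
\[
\nrm{\nabla g}\le\lambda_i:=4\rho_iH^{\frac1{1+\nu}}(5\Delta_i)^{\frac\nu{1+\nu}}/\Delta_i .
\]
Since $g$ rises from $0$ to $1$ inside the unit ball, $\lambda_i\ge1$.

Let $\bar g$ be the supremum of the tangent planes of $g$ at points of $Z$. It is convex and $\lambda_i$-Lipschitz, and it equals $g$ on $Z$. By convexity along rays from $\mathbf 0$, it is at least $1$ outside $Z$. Hence $\min\{\bar g,1\}=\min\{g,1\}$, and we can run the algorithm of Lemma~\ref{lem:descent} on $\bar g$. With $P_i=10^6d\lambda_i$, the function $\bar g$ is admissible whenever $h_i(\x)>2\Delta_i$.

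The $\lambda_i$ grow geometrically because $\frac1{1+\nu}>\frac1q$, and $\lambda_I=\Theta(\kappa)$. The failure bound and the summation in Step 7 now apply unchanged.
\end{proof}

\section{Conclusion and Future Work}

We have shown that the classical first-order complexity of convex minimization is not a barrier for quantum algorithms. Lipschitz convex functions can be minimized with $\tO(d^{1/3}\kappa+\sqrt{d\kappa})$ quantum value queries. For $d$ between $\kappa^{3/2}$ and $\kappa^3$, this improves polynomially on both the subgradient method and cutting-plane methods.

We do not prove a matching lower bound. At $d=\kappa^2$, the quantum complexity lies between $\tilde\Omega(\sqrt d)$, which follows from \citet{GKNSa}, and $\tO(d^{5/6})$. The dimension above which the subgradient method is optimal lies between about $\kappa^3$ and $\kappa^4$. A gate-efficient implementation remains open. So does the existence of a speedup for $1/5\le\nu<1$ or with oracles of order two and higher.

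\appendix
\section*{Appendices}

\section{Proofs of the Technical Lemmas in Section~\ref{sec:main}}

\subsection{Properties of Jump Dynamics}\label{app:jump}

\begin{proof}[Proof of Lemma~\ref{lem:evol}]
We first settle regularity. For an integer $a\ge0$, let $\Sigma^a$ be the space of $\psi$ with $\x^\alpha\partial^\beta\psi\in L^2$ for all $|\alpha|+|\beta|\le a$. The group $e^{-itK}$ commutes with $\p$, and $e^{itK}\x e^{-itK}=\x+t\p/m$. So it is strongly continuous on $\Sigma^a$, and uniformly bounded there for $|t|\le1$. Multiplication by $z_j(t)$ or $L_j(t)$ is bounded on $\Sigma^a$ and norm-continuous in $t$. Hence the Dyson series for $Y_j(t,s)$ around $e^{-i(t-s)K}$ converges uniformly on every $\Sigma^a$.

It follows that $\Psi(t)(r)$ is a Schwartz function. In every $\Sigma^a$, it and its derivative
$\partial_t\Psi(t)(r)=-(iK+z_j)\Psi(t)(r)$
are continuous on $0\le t_1\le\dots\le t_j\le t\le1$. We may therefore apply Leibniz's rule to
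\[
\av{\Psi,B\Psi'}=\sum_{j=0}^n\int_{0<t_1<\dots<t_j<t}\av{\Psi(t)(r),B_j\Psi'(t)(r)}\,dr .
\]
Differentiating the integrand produces the operator
$\partial_tB_j+(iK-\bar z_j)B_j-B_j(iK+z'_j)$.
The integral over records of length $j+1$ also has a boundary term at $t_{j+1}=t$. There $\Psi(t)(r,t)=L_j(t)\Psi(t)(r)$, and likewise for $\Psi'$. This contributes $L_jB_{j+1}L'_j$ on records of length $j$, which proves the formula. For $B=I$ and $\Psi'=\Psi$, the operator is $-\Gamma_j+L_j^2=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sim}]
For each system define $u\in\mathcal L$ by
\[
u(t)=\frac{W+z}{\sqrt{2W}}\,\Psi(t)\otimes e_0,
\qquad\text{so that}\qquad
(Ou)(t)=\frac{W-z}{\sqrt{2W}}\,\Psi(t)\otimes e_1+L\Psi(t)\otimes e_2 .
\]
Since $|W+z|^2\le2W^2+2|z|^2$ and $|z|^2=U^2+\Gamma^2/4$, condition \eqref{eq:moment} gives $\nrm u^2\le3W$.

For any two systems we have the pointwise identity
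\[
\frac{(W-\bar z)(W-z')}{2W}+LL'-\frac{(W+\bar z)(W+z')}{2W}=-\bar z-z'+LL' .
\]
The right side is the operator of Lemma~\ref{lem:evol} for $B=I$. Integrating over $t\in[0,1]$ gives
\[
\av{\Psi(0),\Psi'(0)}+\av{Ou,O'u'}=\av{\Psi(1),\Psi'(1)}+\av{u,u'} .
\]
So the families $\{\Psi(0)\oplus Ou\}$ and $\{\Psi(1)\oplus u\}$ have the same inner products. Hence one linear isometry $S$ between their closed spans satisfies
\[
S\big(\Psi(0)\oplus Ou\big)=\Psi(1)\oplus u\qquad\text{for every system in the family.}
\]
Enlarge $\mathcal L$ by a separable infinite-dimensional summand on which $O$ is the identity. Both spans then have separable infinite-dimensional complements, so $S$ extends to a unitary on $\mathcal H\oplus\mathcal L$. This unitary depends only on the family.

The rest is the catalyst argument of \citet{BY}. The circuit acts on $(\C^N\otimes\mathcal H)\oplus\mathcal L$. For $l=1,\dots,N$, step $l$ first applies $I\oplus O$. It then applies $S$ on the subspace $(|l\rangle\otimes\mathcal H)\oplus\mathcal L$ and the identity on its complement. Suppose the circuit starts from
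\[
\Big(N^{-1/2}\sum_{l=1}^N|l\rangle\otimes\Psi(0)\Big)\oplus N^{-1/2}u .
\]
Step $l$ changes the $l$-th copy of $\Psi(0)$ into $\Psi(1)$ and restores the last summand. So the final vector is the same expression with $\Psi(1)$ in place of $\Psi(0)$. Deleting the summand $N^{-1/2}u$ from the input and from the output causes a total error of at most $2\nrm u/\sqrt N\le2\sqrt{3W/N}$.
\end{proof}

\subsection{Properties of the Construction}\label{app:wall}

\begin{proof}[Proof of Lemma~\ref{lem:init}]
The density $\gamma^2$ is Gaussian with covariance $(d/P^2)I$. Hence $\nrm{\nabla\gamma}=P/2$ and $\nrm{\X\gamma}^2=d^2/P^2+\nrm{\x^\ast}^2\le2$.

Take a smooth $\zeta:\R\to[0,1]$ with $\zeta=1$ on $(-\infty,0]$, $\zeta=0$ on $[1/20,\infty)$ and $|\zeta'|\le40$. Since $\varphi_+\le g_+$, we have $(1-\zeta(\varphi))^2\le1-\zeta(\varphi)\le40g_+$. By \eqref{eq:adm}, $\nrm{\gamma-\zeta(\varphi)\gamma}^2\le40\cdot10^{-6}<0.01^2$.

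Let $\psi_0=\zeta(\varphi)\gamma/\nrm{\zeta(\varphi)\gamma}$. The denominator lies in $[0.99,1]$, so $\nrm{\psi_0-\gamma}\le0.02$. Also
\[
\nrm{\nabla\psi_0}\le\frac{P/2+40\lambda}{0.99}\le41P\le m,\qquad
\nrm{\X\psi_0}^2\le\frac2{0.99^2}\le3 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:precision}]
Let $[\x]$ be the net point nearest to $\x$, with ties broken in a fixed order. Let $\hat g$ be the oracle's approximation of $\min\{g,1\}$. Define $\hat\varphi(\x)=\chi(\hat g([\x]))$ for $\nrm\x\le1$, and $\hat\varphi(\x)=\chi(1)$ otherwise. The function $\chi$ is $1$-Lipschitz and constant on $[1,\infty)$. Smoothing, rounding and evaluation each contribute an error of at most $\lambda\delta$. So $|\hat\varphi-\varphi|\le3\lambda\delta$ everywhere.

Define $\hat O$ by \eqref{eq:O} and \eqref{eq:wall} with $\hat\varphi$ in place of $\varphi$. To apply it, write $[\x]$ into the query register and query. Then apply the reflection determined by $t,j,\x$ and the answer. Query again to erase the answer, and erase $[\x]$. Where the control is off, query a fixed point twice and omit the reflection.

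For $j=n$ the two reflections agree. For $j<n$, regard $z$, $L$ and $\omega$ as functions of $y$. Then $|\partial_yz|\le(1+k)|z|$ and $|\partial_yL|\le\frac{1+k}2L$. Also $|W+z|^2\ge W^2+|z|^2$, because $\operatorname{Re}z\ge0$. So the $e_1$-coordinate of $\omega$ has a derivative of modulus
\[
\frac{2W|\partial_yz|}{|W+z|^2}\le1+k .
\]
The $e_2$-coordinate has modulus at most $1$ and a logarithmic derivative of modulus at most $\frac32(1+k)$. Thus $\nrm{\partial_y\omega}\le5k$, and
\[
\nrm{\hat O-O}\le2\sqrt2\,\sup\nrm{\hat\omega-\omega}\le3\cdot5k\cdot\frac{3\lambda\delta}{\ell}=\frac1{100N}.\qedhere
\]
\end{proof}

The resulting algorithm needs only a finite workspace. There are finitely many possible tables of oracle answers and finitely many steps, so only finitely many states can occur. Their workspace components span a finite-dimensional space. Each oracle-independent unitary, restricted to the span of the states that reach it, extends to a unitary on this space tensored with the query registers. The final measurement has finitely many outcomes and restricts to the same space. On the summand $\mathcal L$ it may return any fixed net point.

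\begin{proof}[Proof of Lemma~\ref{lem:extend}]
The function $f_0=f-f(\mathbf 0)+2$ takes values in $[1,3]$. Its perspective $\pi(\x,t)=tf_0(\x/t)$ is jointly convex on the convex set $\{t\ge\tau(\x)\}$, and is $1$-Lipschitz in $\x$. For $t'\ge t\ge\tau(\x)$,
\[
\pi(\x,t')-\pi(\x,t)=(t'-t)f_0(\x/t')+t\big(f_0(\x/t')-f_0(\x/t)\big).
\]
The last term has modulus at most $\nrm\x_\circ(t'-t)/t'\le t'-t$. So $\pi$ is nondecreasing and $4$-Lipschitz in $t$. Therefore $\tilde f(\x)=\min_{t\ge\tau(\x)}\pi(\x,t)$, which is convex.

If $\tau(\x)\le\tau(\y)$, comparing both values with $\pi(\x,\tau(\y))$ gives $|\tilde f(\x)-\tilde f(\y)|\le5\nrm{\x-\y}_\circ$. Finally, $\tilde f(\x)\ge f_0(\x/\tau(\x))$, with equality on the ball. So $\min\tilde f=\min f_0$, and the remaining claims follow.
\end{proof}

\section{Proof of the Technical Lemma in Section~\ref{sec:other}}\label{app:other}

\begin{proof}[Proof of Lemma~\ref{lem:grad}]
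Let $a=\nrm{\nabla F(\x)}$, which we may assume is positive. Put $\theta(t)=F(\x-t\nabla F(\x)/a)$. Since $\mathcal Q$ is compact, $\theta$ has a minimizer $t_1>0$, and the segment for $0\le t\le t_1$ lies in $\mathcal Q$. On this segment $\theta'(t)\le-a+Ht^\nu$. As $\theta'(t_1)=0$, we get $t_1\ge t_0:=(a/H)^{1/\nu}$. Hence
\[
F(\x)-\min F\ge\int_0^{t_0}(a-Ht^\nu)\,dt=\frac\nu{1+\nu}\,a^{\frac{1+\nu}\nu}H^{-\frac1\nu}.
\]
Solve for $a$, and use $b^{1/b}\le2$ with $b=(1+\nu)/\nu$.
\end{proof}

\end{document}
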